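\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\kb}{\bar{k}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Abelian surfaces without abelian points and the Frey--Jarden question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an abelian variety over a function field $K$, we study its points over the maximal abelian extension of $K$. We construct explicit abelian surfaces, over $\RR(t)$ and $\QQ(s,t)$ among other fields, whose only such point is the origin. Over these fields, two is the least dimension in which the question of Frey and Jarden has a negative answer.
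\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be a non-zero abelian variety over a field $K$, and let $K^{\ab}$ be the maximal abelian extension of $K$. We call the elements of $A(K^{\ab})$ \emph{abelian points}. Frey and Jarden \cite{FJ} proved that every elliptic curve over $\QQ$ has infinite rank over $\QQ^{\ab}$, and asked whether the same holds for abelian varieties of any dimension. Their argument is one of specialization, and the question is natural over any Hilbertian field, which is the setting of \cite{Petersen}.

Two kinds of methods have been used to produce abelian points. Arguments with root numbers, as in \cite{Kobayashi}, are tied to global fields and rest on conjectures about $L$-functions. Geometric arguments look for an abelian cover of the line that maps to $A$, and then specialize \cite{RW, Petersen, IL}. They are unconditional and make little use of the ground field.

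We show here that over function fields the answer is negative as soon as the dimension exceeds one. The examples are Weil restrictions of elliptic curves with $j$-invariant $0$ or $1728$, which are the cases that the geometric arguments leave out. The question over number fields is not settled by this paper.

\subsection{Statement of results and relation to the literature}

Rosen and Wong \cite{RW} gave a positive answer for Jacobians of cyclic covers of the line, and Petersen \cite{Petersen} extended it to abelian covers over Hilbertian fields. In particular, the answer is positive for Jacobians of curves of genus two. Another basic class of abelian surfaces consists of Weil restrictions of elliptic curves along quadratic extensions. Im and Larsen \cite{IL} proved that an elliptic curve over a quadratic field has infinite rank over $\QQ^{\ab}$, provided that $j\neq 0,1728$. The restriction comes from the geometry of a Kummer surface, and the same two values are exceptional in the work of Kuwata and Wang \cite{KW} on simultaneous quadratic twists.

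In the other direction, Pirola \cite{Pirola} showed that a very general complex abelian variety of dimension at least three contains no hyperelliptic curve. This concerns only quadratic extensions and has no analogue for surfaces, since every complex abelian surface contains hyperelliptic curves. To our knowledge, no abelian surface over a Hilbertian field was known to have finite rank over $K^{\ab}$. Our main theorem provides one.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic zero containing an element $s$ that is transcendental over $\QQ$, and let $K=k(t)$. Consider the elliptic curve
\[
E\colon\quad y^2=x^3+\frac{1}{t+\sqrt t+s}
\]
over $K(\sqrt t)$, and the abelian surface $A=\Res_{K(\sqrt t)/K}E$.
\begin{itemize}
\item[i)] If $k$ contains no primitive cube root of unity, then $E(K^{\ab})=0$ and $A(K^{\ab})=0$.
\item[ii)] If $k$ contains a primitive cube root of unity, then $E(K^{\ab})$ and $A(K^{\ab})$ have infinite rank.
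\end{itemize}
\end{theorem}

Every elliptic curve over $k(t)$ has infinite rank over $k(t)^{\ab}$ (Proposition \ref{prop:dimone}), so the dimension in i) cannot be lowered. In two variables, the method also treats the second exceptional $j$-invariant, and it gives threefolds over any field of constants, including $\mathbb{C}$.

\begin{theorem}\label{thm:two}
Let $k$ be a field of characteristic zero and let $K=k(s,t)$, where $s$ and $t$ are indeterminates.
\begin{itemize}
\item[i)] If $\sqrt{-1}\notin k$, then the Weil restriction to $K$ of $y^2=x^3+(s+\sqrt t)x$ is an abelian surface with exactly four abelian points.
\item[ii)] Let $E_0/k$ be an elliptic curve without complex multiplication over $\kb$, and let $u$ be a root of $T^3-T^2+sT-t$. The Weil restriction from $K(u)$ to $K$ of the quadratic twist of $E_0$ by $u$ is an abelian threefold with finitely many abelian points.
\end{itemize}
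\end{theorem}

Consequently, the hypothesis $j\neq0,1728$ of Im and Larsen cannot be removed by an argument valid over all Hilbertian fields, or even over all finitely generated fields of characteristic zero.

The proof treats $s$ as a second variable. A point then gives a holomorphic $1$-form on a surface, an elementary instance of Manin's method \cite{Manin}; for the link between Mordell--Weil groups with $j=0$ and cyclic covers of the plane, see \cite{CL}. The forms attached to an abelian point have wedge products that descend and must vanish, so they all belong to one pencil. This step follows de Franchis's classical treatment of irregular double planes and the Castelnuovo--de Franchis lemma (see \cite{Beauville, CC}). We then show that the branch points of $E$ and of its conjugate cannot be fitted into the fibers of one pencil.

Section \ref{sec:pre} collects the background. In Section \ref{sec:pencil} we attach a pencil to an abelian point. Both theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:examples} gives examples and consequences.

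\subsection*{Notation}
All fields have characteristic zero. Composita are taken in a fixed algebraic closure, and $\mu_n$ is the group of $n$-th roots of unity. The rank of an abelian group $M$ is $\dim_\QQ M\otimes\QQ$.

\section{Preliminaries}\label{sec:pre}

\subsection{Twists and Weil restrictions}

\begin{definition}\label{def:admissible}
An \emph{admissible pair} over $k$ consists of an elliptic curve $E_0\colon Y^2=X^3+a_4X+a_6$ over $k$ and an integer $n$, of one of the following types:
\begin{itemize}
\item[a)] $n=2$ and $E_0$ has no complex multiplication over $\kb$;
\item[b)] $n=4$, $(a_4,a_6)=(1,0)$ and $\mu_4\not\subset k$;
\item[c)] $n=6$, $(a_4,a_6)=(0,1)$ and $\mu_6\not\subset k$.
\end{itemize}
\end{definition}

In each case $\OO=\End_{\kb}(E_0)$ is $\ZZ[\mu_n]$. For a non-zero element $u$ of an extension of $k$, choose $U$ with $U^n=u$ and put
\[
E_u\colon\quad y^2=x^3+a_4U^4x+a_6U^6 .
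\]
This curve is defined over $k(u)$. Over $k(U)$ it is isomorphic to $E_0$ by
\begin{equation}\label{eq:iso}
P=(x,y)\longmapsto Q_P=(x/U^2,\ y/U^3).
\end{equation}

Let $K_1/K$ be a finite extension with Galois closure $K'$, and let $A=\Res_{K_1/K}E$. Then
\begin{equation}\label{eq:weil}
A(K^{\ab})=E(K_1\otimes_KK^{\ab})\subseteq\prod_\sigma E^\sigma(K'K^{\ab}),
\end{equation}
where $\sigma$ runs over the $K$-embeddings of $K_1$ in $K'$. The factors on the right are isomorphic groups, and equality holds when $K_1/K$ is quadratic.

\subsection{Forms of the first kind}

Let $C$ be an algebraically closed field, and let $F$ be an extension of $C$ of transcendence degree two, not necessarily finitely generated. We write $\Omega^i_F$ for $\Omega^i_{F/C}$. For $f,h\in\bar F$, one has $df\wedge dh=0$ if and only if $f$ and $h$ are algebraically dependent over $C$.

\begin{definition}
A form in $\Omega^i_{\bar F}$ is \emph{of the first kind} if it is a regular form on a smooth projective surface over $C$ whose function field is contained in $\bar F$.
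\end{definition}

Regular forms pull back to regular forms, so finitely many forms of the first kind are regular on a common surface. Hence they are closed, and they are stable under $C$-linear combinations, wedge products and automorphisms of $\bar F/C$. A rational $2$-form with a pole still has a pole after a generically finite pull-back. Therefore no non-zero $2$-form of the first kind is defined over a purely transcendental extension of $C$.

\begin{lemma}\label{lem:forms}
Let $E_0$ be an elliptic curve over $C$, with invariant differential $\eta$ and endomorphism ring $\OO$, embedded in $C$ by its action on $\eta$. For $Q\in E_0(\bar F)$, the form $Q^*\eta$ is of the first kind. The map $Q\mapsto Q^*\eta$ is $\OO$-linear and has kernel $E_0(C)$. It sends points that are $\OO$-linearly independent modulo $E_0(C)$ to $C$-linearly independent forms.
\end{lemma}

\begin{proof}
Points $Q_1,\dots,Q_m$ define a morphism $S\to E_0^m$ from some smooth projective surface $S$. Regularity and linearity are standard, and $Q_i^*\eta=0$ exactly when $Q_i$ is constant. If the $Q_i$ are independent modulo constants, no non-zero homomorphism $E_0^m\to E_0$ is constant on $S$. The Albanese variety of $S$ then surjects onto $E_0^m$, so pull-back of invariant $1$-forms is injective.
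\end{proof}

\subsection{Ramified points}

The following well-known criterion is all we need to produce points.

\begin{lemma}\label{lem:independent}
Let $E$ be an elliptic curve over a finite extension $K'$ of $k(t)$, and let $P_1,P_2,\dots$ be algebraic points of $E$. Suppose that for every $i$ there is a place of $K'/k$ of good reduction that ramifies in $K'(P_i)$ but not in $K'(P_j)$ for any $j<i$. Then the $P_i$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose that $\sum_{j\le i}m_jP_j=0$ with $m_i\ne0$. Choose an element $\gamma$ of an inertia group at the $i$-th place that moves $P_i$. It fixes $P_j$ for $j<i$, so $\gamma P_i-P_i$ is a non-zero torsion point. This point lies in the kernel of reduction, which is torsion-free in residue characteristic zero \cite[VII.3.1]{Silverman}. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:dimone}
Every elliptic curve over $k(t)$ has infinite rank over the compositum of the quadratic extensions of $k(t)$.
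\end{proposition}

\begin{proof}
Write the curve as $y^2=f(x)$, with $f$ a monic cubic over $k[t]$. Choose integers $a_1,a_2,\dots$ inductively and put $x_i=1/(t-a_i)$. We require that the discriminant of $f$, and $f(x_j)$ for all $j<i$, be units at $t=a_i$. Since $f(x_i)$ has a pole of order $3$ there, Lemma \ref{lem:independent} applies to the points $(x_i,\sqrt{f(x_i)})$.
\end{proof}

\section{The pencil attached to an abelian point}\label{sec:pencil}

In this section we fix the following data.
\begin{itemize}
\item A rational function field $K$ over $k$, and a finite Galois extension $K'/K$ in which $k$ is algebraically closed. We put $F=K'\kb$, so that $\Gal(F/K\kb)=\Gal(K'/K)$.
\item An admissible pair $(E_0,n)$ over $k$, and an algebraically closed subfield $C\subseteq\kb$ that contains $a_4,a_6$ and over which $F$ has transcendence degree two.
\item An element $u\in K'^*$ with conjugates $u=u_1,u_2,\dots,u_r$ over $K$, such that $u_2/u_1$ is not a square in $F$. We choose $U_i$ with $U_i^n=u_i$, and take $U=U_1$.
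\end{itemize}

\begin{definition}
We say that $u$ \emph{has no canonical forms} if, for all $i$ and $j$ (including $i=j$), the space $U_iU_j\,\Omega^2_F$ contains no non-zero form of the first kind.
\end{definition}

Let $L/K$ be a finite abelian extension containing $\mu_n$. Put $N=LF$ and $\Gamma=\Gal(N/F)$. We use the fact that $L$ is abelian over $K$, and not merely over $K'$, through the next lemma.

\begin{lemma}\label{lem:central}
The group $\Gamma$ is central in $\Gal(N/K\kb)$. If $u$ has an $m$-th root in $N$, then $u_2/u_1$ is an $m$-th power in $F$.
\end{lemma}

\begin{proof}
The group $\Gal(N/K\kb)$ embeds in $\Gal(L\kb/K\kb)\times\Gal(F/K\kb)$, and $\Gamma$ lands in the first factor, which is abelian. Now let $w\in N$ satisfy $w^m=u$, and let $\tau\in\Gal(N/K\kb)$ send $u_1$ to $u_2$. Each element of $\Gamma$ multiplies $w$ and $\tau w$ by the same root of unity. Hence $\tau w/w\in F$.
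\end{proof}

Let $\eta=dX/Y$. For $P\in E_u(N)$, define $\delta(P)=U^{-1}Q_P^*\eta$. If $P=(x,y)$ with $y\neq0$, then \eqref{eq:iso} gives
\[
\delta(P)=\frac1y\Big(dx-\frac{2x}{n}\,\frac{du}{u}\Big),
\]
and $\delta(P)=0$ if $2P=0$. Thus $\delta\colon E_u(N)\to\Omega^1_N$ is $\OO$-linear and $\Gamma$-equivariant, and $U\delta(P)$ is of the first kind.

\begin{lemma}\label{lem:kernel}
The kernel of $\delta$ is killed by $2$.
\end{lemma}

\begin{proof}
Suppose that $\delta(P)=0$ and $y\neq0$. Then $Q_P\in E_0(C)$, so $y=cU^3$ with $c\in C^*$, and $U^3\in N$. For each of $n=2,4,6$, this implies that $u$ is a square in $N$. By Lemma \ref{lem:central}, $u_2/u_1$ is then a square in $F$, contrary to our assumption.
\end{proof}

\begin{lemma}\label{lem:pair}
Suppose that $E_u(LK')$ contains a point $P$ with $2P\neq0$. Then there are a character $\psi\colon\Gamma\to C^*$ and non-zero forms $\alpha,\beta\in\Omega^1_N$, on which $\Gamma$ acts through $\psi$ and $\psi^{-1}$ respectively, such that $U\alpha$ and $U\beta$ are of the first kind.
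\end{lemma}

\begin{proof}
Let $G=\Gal(LK'/K')$. This is an abelian group, and $\Gamma$ embeds in it by restriction. Let $M\subseteq E_u(LK')$ be the $\OO$-module generated by the $G$-orbit of $P$, and let $W$ be the $C$-span of $\delta(M)$. By Lemmas \ref{lem:forms} and \ref{lem:kernel}, $W$ is non-zero and is isomorphic to $M\otimes_\OO C$ as a representation of $\Gamma$.

We claim that the character of $W$ takes rational values. This is clear if $\OO=\ZZ$. Otherwise $\mu_n\not\subset k$, so $\mu_n\not\subset K'$, and some $\iota\in G$ acts on $\mu_n$ by inversion. Then $\iota$ acts conjugate-linearly on the $\QQ(\mu_n)$-vector space $M\otimes\QQ$, and it commutes with $\Gamma$. The trace of any element of $\Gamma$ on this space is therefore equal to its conjugate, which proves the claim.

It follows that each character $\psi$ of $\Gamma$ occurs in $W$ with the same multiplicity as $\psi^{-1}$. Choose $\psi$ occurring in $W$, and take eigenvectors $\alpha,\beta\in W$.
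\end{proof}

\begin{proposition}\label{prop:pencil}
Suppose that $u$ has no canonical forms and that $E_u(K'K^{\ab})$ is not killed by $2$. Then there are $f_{ij}\in F^*$ such that the functions
\[
H_{ij}=u_iu_jf_{ij}^{\,n}\qquad(1\le i,j\le r)
\]
generate a field of transcendence degree at most one over $C$.
\end{proposition}

\begin{proof}
Choose $L$ so that Lemma \ref{lem:pair} applies. For each $i$, choose $\tau_i\in\Gal(N/K\kb)$ with $\tau_iu=u_i$, and put $\alpha_i=\tau_i\alpha$ and $\beta_i=\tau_i\beta$. By Lemma \ref{lem:central}, $\Gamma$ acts on every $\alpha_i$ through $\psi$ and on every $\beta_i$ through $\psi^{-1}$. Any extension of $\tau_i$ to $\bar F$ sends $U$ to $U_i$ times a root of unity. So $U_i\alpha_i$ and $U_i\beta_i$ are of the first kind, and in particular they are closed.

The form $\alpha_i\wedge\beta_j$ is $\Gamma$-invariant, so it lies in $\Omega^2_F$. Its product with $U_iU_j$ is of the first kind. Since $u$ has no canonical forms,
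\[
\alpha_i\wedge\beta_j=0\qquad\text{for all } i,j.
\]
Hence all the $\alpha_i$ and $\beta_j$ are proportional over $N$.

Write $\alpha_2=g\alpha_1$. The function $g$ is $\Gamma$-invariant, so $g\in F^*$. The closed forms $U_2\alpha_2$ and $U_1\alpha_1$ have ratio $gU_2/U_1$, and therefore $d(gU_2/U_1)\wedge\alpha_1=0$. Put $H=g^nu_2/u_1\in F$. As $n$ is even, $H$ is not a square in $F$, so $H\notin C$. Thus $dH$ is non-zero and proportional to $\alpha_1$.

We may now write $\alpha_i=A_i\,dH$ and $\beta_j=B_j\,dH$, with $A_i,B_j\in N^*$. The product $f_{ij}=A_iB_j$ is $\Gamma$-invariant, so it lies in $F^*$. Since $U_i\alpha_i$ and $U_j\beta_j$ are closed,
\[
d(U_iA_i)\wedge dH=d(U_jB_j)\wedge dH=0.
\]
Hence $U_iA_i$ and $U_jB_j$ are algebraic over $C(H)$, and so is the function $H_{ij}=(U_iA_i\cdot U_jB_j)^n$.
\end{proof}

\section{No abelian points}\label{sec:proofs}

\subsection{One variable}

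Let $k$, $s$ and $K=k(t)$ be as in Theorem \ref{thm:main}. Put $z=\sqrt t$, $K'=k(z)$, $F=\kb(z)$ and
\[
p(z)=z^2+z+s,\qquad u_1=\frac1{p(z)},\qquad u_2=\frac1{p(-z)}.
\]
Complete $s$ to a transcendence basis of $k$ over $\QQ$. Let $C$ be the algebraic closure in $\kb$ of the field generated by the other members of this basis. Then $\{s,z\}$ is a transcendence basis of $F$ over $C$.

Let $R=\{z_1,z_2\}$ be the set of roots of $p$. The points $\pm z_1,\pm z_2,0,\infty$ are distinct. In particular, $u_2/u_1$ is neither a square nor a cube in $F$. We take $n=6$ and $E_0\colon Y^2=X^3+1$, so that $E=E_{u_1}$.

\begin{lemma}\label{lem:nocanonical}
The element $u_1$ has no canonical forms.
\end{lemma}

\begin{proof}
Suppose that $U_iU_j\,q(z)\,dz\wedge ds$ is of the first kind, with $q\in\kb(z)$ non-zero. It is regular on a smooth projective surface on which $z$, $q$, $U_i$ and $U_j$ are rational functions and $s$ is a morphism to $\PP^1$. Restricting to the generic fiber of $s$, we see that $U_iU_j\,q(z)\,dz$ is a regular differential on a finite cover of the $z$-line over $\kb$.

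On such a cover, a differential with leading term $(z-a)^\rho dz$ is regular above $a$ only if $\rho>-1$. One with leading term $z^\rho dz$ is regular above $\infty$ only if $\rho<-1$. At a finite point, $U_iU_j$ has exponent $0$, $-1/6$ or $-1/3$, so $q$ is a polynomial. At infinity we then have $\rho=\deg q-2/3>-1$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:nopencil}
For all $f_1,f_2\in F^*$, the functions $H_1=u_1^2f_1^6$ and $H_2=u_1u_2f_2^6$ are algebraically independent over $C$.
\end{lemma}

\begin{proof}
Suppose not. Since $H_2\notin\kb$, the field $C(H_1,H_2)$ is the function field of a curve over $C$ that becomes dominated by the $z$-line over $\kb$. This curve has genus zero. Hence
\[
H_1=h_1\circ\varphi,\qquad H_2=h_2\circ\varphi,
\]
where $h_1,h_2\in C(T)$, and $\varphi\in\kb(z)$ has degree $d\ge1$.

For $b\in\PP^1(\kb)$, let $c(b)\in(\ZZ/6)^2$ be the class of $(\ord_bh_1,\ord_bh_2)$. Let $e_\xi$ be the ramification index of $\varphi$ at $\xi$. Comparing orders at $\xi$ gives
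\begin{equation}\label{eq:orders}
e_\xi\cdot c(\varphi(\xi))=
\begin{cases}
(-2,-1)&\text{if }\xi\in R,\\
(0,-1)&\text{if }\xi\in -R,\\
(4,4)&\text{if }\xi=\infty,\\
(0,0)&\text{otherwise.}
\end{cases}
\end{equation}
Call the five points of $R\cup(-R)\cup\{\infty\}$ \emph{marked}. The first two vectors in \eqref{eq:orders} have order $6$. Neither is a multiple of the other, and $(4,4)$ is a multiple of neither. This has the following consequences.
\begin{itemize}
\item[(1)] No fiber of $\varphi$ meets two of the sets $R$, $-R$ and $\{\infty\}$.
\item[(2)] In a fiber that meets $R$ or $-R$, the unmarked points have index divisible by $6$. The marked points have index $\pm1$ modulo $6$, with the same sign if there are two of them.
\item[(3)] In the fiber through $\infty$, all other points have index divisible by $3$.
\end{itemize}
We also recall that, by the Hurwitz formula, $m$ distinct fibers of $\varphi$ contain at least $(m-2)d+2$ points in total.

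Suppose first that $d$ is odd. By (1) and (2), the points $\pm z_1,\pm z_2$ lie in four distinct fibers, each of which has at most $1+(d-1)/6$ points. So
\[
2d+2\le4+\tfrac23(d-1),
\]
and $d=1$. By \eqref{eq:orders}, the images of these four points are zeros or poles of $h_2$, so they lie in $\PP^1(C)$. Their cross-ratio is therefore in $C$. But a cross-ratio of $z_1,-z_1,z_2,-z_2$ is
\[
\Big(\frac{z_1-z_2}{z_1+z_2}\Big)^2=1-4s\notin C.
\]

Suppose now that $d$ is even. By (2), the set $R$ lies in a single fiber, and so does $-R$. Counting the points of these two fibers and of the fiber through $\infty$, we obtain
\[
d+2\le2\Big(2+\frac{d-2}6\Big)+1+\frac{d-1}3=4+\frac{2d}3 .
\]
Hence $d\le6$. The indices at $z_1$ and $z_2$ cannot then both be $-1$ modulo $6$, so (2) gives $d\equiv2\pmod6$, that is, $d=2$. It follows that $\varphi$ is a M\"obius transform of $p(z)/p(-z)$. Since $p(z)-p(-z)=2z$, the fiber through $\infty$ consists of $\infty$ and $0$, each with index one. This contradicts (3).
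\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
i) The pair $(E_0,6)$ is admissible and $K'\subset K^{\ab}$. By Proposition \ref{prop:pencil} and Lemmas \ref{lem:nocanonical} and \ref{lem:nopencil}, the group $E(K^{\ab})$ is killed by $2$. A point of order $2$ satisfies $x^3=-u_1$. This is ruled out by Lemma \ref{lem:central}, since $u_2/u_1$ is not a cube in $F$. Thus $E(K^{\ab})=0$, and $A(K^{\ab})=0$ by \eqref{eq:weil}.

ii) Write $u_1=b+cz$ with $b,c\in K$. For $g\in K^*$, put $m=1-2gb+g^2c^2t$, so that
\[
(1+gcz)^2=m+2gu_1.
\]
If $m\neq0$ and $w^6=2gm^2$, it follows that
\[
P=\Big(\frac m{w^2},\ \frac{m(1+gcz)}{w^3}\Big)
\]
lies on $E$, and $K'(P)=K'(w)$. As $\mu_6\subset k$, this field is abelian over $K$.

Take $g=t-a$, where $a$ is a non-zero integer such that $b$ and $c$ are regular at $t=a$ and $u_1$ is a unit above this place. Then $E$ has good reduction above $t=a$, and $2gm^2$ has a simple zero there, so $K'(P)/K'$ is ramified. Choose such integers $a_1,a_2,\dots$ inductively, so that the values of $2gm^2$ for $a_1,\dots,a_{i-1}$ are units at $t=a_i$. The resulting points are independent by Lemma \ref{lem:independent}, and \eqref{eq:weil} gives the assertion for $A$.
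\end{proof}

\subsection{Two variables}

Here we take $C=\kb$, and a valuation replaces Lemma \ref{lem:nopencil}. For $F=C(v,w)$, let $\nu_{v,w}\colon F^*\to\ZZ^2$ be the valuation that sends a polynomial in $v,w$ to its lexicographically least exponent. Two functions with linearly independent values are algebraically independent over $C$, because distinct monomials in them have distinct values.

\begin{proof}[Proof of Theorem \ref{thm:two}]
i) Take $n=4$, $u_1=s+\sqrt t$ and $u_2=s-\sqrt t$, so that $F=C(u_1,u_2)$. The field $F(U_1,U_2)=C(U_1,U_2)$ is purely transcendental over $C$, so $u_1$ has no canonical forms. For any choice of the $f_{ij}$, the values of $\nu_{u_1,u_2}$ on $H_{11}$ and $H_{12}$ are congruent to $(2,0)$ and $(1,1)$ modulo $4$. Their determinant is $2$ modulo $4$, so $H_{11}$ and $H_{12}$ are algebraically independent.

By Proposition \ref{prop:pencil}, the group $E_{u_1}(K^{\ab})$ is killed by $2$. Lemma \ref{lem:central} excludes the points with $x^2=-u_1$, so this group consists of the origin and $(0,0)$. Now apply \eqref{eq:weil}.

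ii) Take $n=2$, and let $K'=k(u_1,u_2,u_3)$ be the splitting field of the cubic. Since $u_1+u_2+u_3=1$, we have $F=C(u_2,u_3)$. The field $F(U_1,U_2,U_3)$ is the function field of the quadric $U_1^2+U_2^2+U_3^2=1$, which is rational over $C$. So $u_1$ has no canonical forms. The values of $\nu_{u_2,u_3}$ on $H_{12}$ and $H_{13}$ are congruent to $(1,0)$ and $(0,1)$ modulo $2$, so these functions are algebraically independent. By Proposition \ref{prop:pencil} and \eqref{eq:weil}, the group of abelian points of the threefold is killed by $2$, and hence is finite.
\end{proof}

\begin{remark}
The derivation in the direction of $s$ is essential to these proofs. They give no information when $K$ is a number field, or when $K=k(t)$ with $k$ algebraic over $\QQ$.
\end{remark}

\section{Examples}\label{sec:examples}

\begin{example}
Take $k=\RR$ and $s=\pi$. By Theorem \ref{thm:main}, the equation
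\[
(t+\sqrt t+\pi)(y^2-x^3)=1
\]
has no solution in any abelian extension of $\RR(t)$. The theorem applies in the same way to $\QQ(s,t)$, and to $\QQ_\ell(t)$ for every prime $\ell\not\equiv1\pmod3$. In each case $E$ is a smooth projective curve over $K^{\ab}$ with exactly one rational point. So $K^{\ab}$ is not large in the sense of Pop \cite{Pop}, and this is detected in genus one.
\end{example}

\begin{example}
Let $A$ be as in Theorem \ref{thm:main} i). It has no closed point of degree two, since quadratic extensions are abelian. Nor is it a quotient over $K$ of the Jacobian of a curve that is an abelian Galois cover of $\PP^1_K$, for instance a double cover. Indeed, such a curve has infinitely many points over $K^{\ab}$, and their differences generate a Zariski dense subgroup of its Jacobian.

Let $S$ be the Kummer K3 surface of $A$. A $K$-point of $S$ lies below a point of $A$ of degree at most two, which must be the origin. Hence $S(K)$ is the set of $K$-points of the exceptional curve above the origin, a copy of $\PP^1_K$. In particular, $S(K)$ is infinite but not Zariski dense.
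\end{example}

\begin{example}
Abelian extensions cannot be replaced by nilpotent ones in Theorem \ref{thm:main} i). Let $K_2$ be the compositum of the quadratic extensions of $K'=k(\sqrt t)$. By Proposition \ref{prop:dimone}, the group $E(K_2)$ has infinite rank. The extension $K_2/K$ is Galois, and its group contains an elementary abelian $2$-group of index two, so it is nilpotent of class at most two. Thus $A$ has no non-zero abelian point, but it has infinite rank over an extension of nilpotency class two.
\end{example}

\end{document}
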